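\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\ZL}{\mathcal Z}
\newcommand{\G}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{defi}{Definition}

\begin{document}

\title[The Spreading Exponent of Ergodic Jacobi Matrices]{The Spreading Exponent of Ergodic Jacobi Matrices with Applications to Spectral Type and Quantum Spin Chains}
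\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast wave packets spread under an arbitrary ergodic Jacobi matrix in the regime of zero Lyapunov exponent. With probability tending to one, the part of a packet with energy $E$ is found at distance $T^{d(E)+o(1)}$ at times of order $T$, whenever the density of states has a local dimension $d(E)$. Nothing is assumed about the underlying dynamics or the spectral type. The upper bound holds on lattices of any dimension, and it shows that the box dimension of the spectrum bounds the growth exponent of the mean displacement. We also extend Kotani theory into the singular spectrum: almost surely, all eigenvalues with zero Lyapunov exponent lie in a fixed set of Hausdorff dimension zero, and there are none if the integrated density of states is H\"older continuous. As an application, we identify the exponent of spin transport in ergodic XY chains.
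\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ergodic Jacobi Matrices}

Let $S$ be an invertible ergodic transformation of a probability space $\Omega$, and let $\E$ denote expectation. Let $a,b:\Omega\to\R$ be bounded and measurable, with $a>0$ almost surely and $\E\log a>-\infty$. We consider the \emph{ergodic Jacobi matrix} $J=J_\omega$ on $\ell^2(\Z)$ given by
\begin{equation}\label{eq:jacobi}
(J\varphi)_n=a_{n-1}\varphi_{n-1}+b_n\varphi_n+a_n\varphi_{n+1},
\qquad a_n=a(S^n\omega),\quad b_n=b(S^n\omega),
\end{equation}
and fix $R\ge1$ with $\|J_\omega\|\le R$. Our question is how far the wave packet $e^{-itJ}\varphi$ has traveled by time $t$.

For absolutely continuous spectrum, the answer is now well understood. Let $X$ be the position operator, $(X\varphi)_n=n\varphi_n$. Fillman \cite{F17} proved that a limit-periodic $J$ with sufficiently good periodic approximants has an asymptotic velocity:
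\begin{equation}\label{eq:velocity}
\lim_{t\to\infty}e^{itJ}\frac{X}{t}e^{-itJ}\varphi=Q\varphi\neq0,\qquad 0\ne\varphi\in D(X).
\end{equation}
See \cite{DLY} for periodic and \cite{GK} for quasi-periodic operators. Very recently, Chen and Li \cite{CL} showed that absolutely continuous spectrum forces ballistic motion for every bounded Jacobi matrix.

For singular spectrum, there has been no general answer. The Guarneri--Combes--Last theory \cite{Gu,Co,Last} bounds transport from below by dimensions of spectral measures. These bounds cannot be reversed, since pure point spectrum is compatible with almost ballistic growth of moments \cite{dRJLS}. The methods of \cite{KKL,DT} give upper bounds, but require estimates on solutions that are proved model by model. On the other hand, physicists have long predicted that anomalous transport in aperiodic media is governed by the scaling of the spectrum and of the density of states; see Geisel--Ketzmerick--Petschel \cite{GKP} and Pi\'echon \cite{Pi}. We prove a law of this kind for all ergodic Jacobi matrices.

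Write $\mu_\varphi$ for the spectral measure of $J$ and $\varphi$, and put $\mu_n=\mu_{\delta_n}$. The \emph{density of states measure} is $k=\E\mu_0$. Its support $\Sigma$ is the almost sure spectrum, and $k$ is the almost sure limit of the normalized eigenvalue counting measures of the truncations of $J$ to $[1,n]$. Let $A_z(n)\in\mathrm{SL}(2,\C)$ be the transfer matrix that sends $(u_1,a_0u_0)$ to $(u_{n+1},a_nu_n)$ when $Ju=zu$. The \emph{Lyapunov exponent} $L(z)=\lim n^{-1}\E\log\|A_z(n)\|\ge0$ obeys the Thouless formula \cite{PF}
\begin{equation}\label{eq:thouless}
L(z)=\int\log|z-x|\,\dd k(x)-\E\log a,\qquad z\in\C.
\end{equation}

\begin{defi}
For $T>1$, put $k_T(E)=k([E-1/T,E+1/T])$. The \emph{lower and upper local dimensions} $\underline d(E)$ and $\overline d(E)$ are the lower and upper limits of $-\log k_T(E)/\log T$ as $T\to\infty$. We set
\[
\ZL=\set{E\in\R:L(E)=0},\quad
\ZL_+=\set{E\in\ZL:\underline d(E)>0},\quad
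\G=\ZL_+\cup\set{E:\overline d(E)=0}.
\]
Thus $\G$ contains every point of $\ZL$ at which $\underline d=\overline d$.

A \emph{state} is a measurable map $\omega\mapsto\varphi_\omega\in\ell^2(\Z)$ with $\|\varphi_\omega\|\le1$; a fixed unit vector is an example. We denote the joint average over $\omega$ and over times up to $T$ by
\[
\E_TF=\frac1T\int_0^T\E F(t)\,\dd t.
\]
\end{defi}

Our main result is a counterpart of \eqref{eq:velocity} on the logarithmic scale. It compares the observable $Y_T$ with the function $d_T$, where
\[
Y_T=\min\set{1,\frac{\log_+|X|}{\log T}},\qquad
d_T(E)=\min\set{1,\frac{-\log k_T(E)}{\log T}}.
\]

\begin{theorem}\label{t:main}
Let $J$ be any ergodic Jacobi matrix, and let $\psi$ be a state with $\chi_\G(J)\psi=\psi$. Then
\[
\lim_{T\to\infty}\E_T\norm{e^{itJ}Y_Te^{-itJ}\psi-d_T(J)\psi}^2=0.
\]
\end{theorem}

\begin{coro}\label{c:exact}
Suppose that $L=0$ and $\underline d=\overline d=d$ hold $k$-almost everywhere, for a constant $d$. Then, for every unit vector $\varphi\in\ell^2(\Z)$ and every $\delta>0$,
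\[
\lim_{T\to\infty}\ \E_T\sum_{T^{d-\delta}\le1+|n|\le T^{d+\delta}}|\langle\delta_n,e^{-itJ}\varphi\rangle|^2=1.
\]
\end{coro}

Theorem~\ref{t:main} comes from two bounds that hold at all energies. Up to factors $T^{o(1)}$, the distance traveled at energy $E$ lies between $1/L(E+i/T)$ and $1/k_T(E)$. Let $\Pi_\ell$ be the projection onto the sites $|n|\le\ell$.

\begin{theorem}\label{t:two}
Let $\varphi$ be a state and $\delta>0$. The following hold as $T\to\infty$, uniformly in $\ell\ge1$.
\begin{enumerate}
\item[(a)] Uniformly over Borel sets $B\subseteq\set{E:\ell L(E+i/T)\le T^{-\delta}}$,
\[
\E_T\norm{\Pi_\ell e^{-itJ}\chi_B(J)\varphi}^2=o(1).
\]
\item[(b)] Uniformly over $|t|\le T$,
\[
\E\norm{\Pi_\ell e^{-itJ}\varphi}^2\ge\E\,\mu_\varphi\big(\{E:\ell k_T(E)\ge T^{\delta}\}\big)-o(1).
\]
\end{enumerate}
\end{theorem}

The proof of (b) also controls moments, and it works in every dimension. For a bounded set $A\subseteq\R$, let $\Nc_A(T)$ be the least number of closed intervals of length $1/T$ that cover $A$.

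\begin{theorem}\label{t:moments}
Let $H=H_\omega$ be uniformly bounded self-adjoint operators on $\ell^2(\Z^\nu)$ whose matrix elements are stationary under translations and vanish beyond a fixed range. Put $k=\E\mu_{\delta_0}$, $\Sigma=\operatorname{supp}k$, and
\[
M_p(t)=\E\sum_n|n|^p|\langle\delta_n,e^{-itH}\delta_0\rangle|^2 .
\]
There is a constant $C$, depending only on $\nu$ and the range, such that for $t>0$ and $0<p<1$,
\begin{equation}\label{eq:moments}
M_1(t)\le C\,\Nc_\Sigma(t),\qquad
M_p(t)\le\frac{C}{1-p}\sum_{j\in\Z}k\Big(\Big[\frac jt,\frac{j+1}t\Big)\Big)^{1-p}.
\end{equation}
In particular, if $D$ is the upper box dimension of $\Sigma$, then $\limsup_{t\to\infty}\frac{\log M_p(t)}{p\log t}$ is at most $D$ for $p\le1$, and at most $1-(1-D)/p$ for $p\ge1$.
\end{theorem}

The proof of (a) has a consequence for the spectral type.

\begin{theorem}\label{t:spectral}
Almost surely, every spectral measure of $J_\omega$ vanishes on all Borel subsets of $\ZL_+$ of packing dimension zero. In particular, $J_\omega$ almost surely has no eigenvalues in $\ZL_+$. The set $\ZL\setminus\ZL_+$ has Hausdorff dimension zero, and it is empty if the integrated density of states is H\"older continuous.
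\end{theorem}

\begin{remark}
We comment on the scope of these results and on earlier work.
\begin{enumerate}
\item If $L$ vanishes on $\Sigma$, then $k$ is the equilibrium measure of $\Sigma$ \cite{Si07}. The exponent in Corollary~\ref{c:exact} is then the dimension of harmonic measure on $\Sigma$, so it depends only on the spectrum as a set.

\item Corollary~\ref{c:exact} applies to the following models, among others.
\begin{itemize}
\item The Fibonacci Hamiltonian at every coupling \cite{BIST,DGY}. Damanik, Gorodetski and Yessen \cite{DGY} computed the exponent of the \emph{front} of the wave packet, and showed that it exceeds $\dim\Sigma$, which in turn exceeds $d$. The corollary identifies $d$ as the exponent of the bulk.
\item Sturmian Hamiltonians with coupling at least $24$ and almost any frequency \cite{BIST,CQ}.
\item The hull of the limit-periodic Jacobi matrix of the Julia set of $x^2-\lambda$, $\lambda>3$ \cite{BBM}. Here $d=\log2/\int\log|2x|\,\dd k(x)$ \cite{Ma}.
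\end{itemize}

\item The closest rigorous results known to us concern particular models. Guarneri--Schulz-Baldes \cite{GSB} and Barbaroux--Schulz-Baldes \cite{BSB} bounded transport from above by spectral dimensions for half-line Jacobi matrices with self-similar spectra. Bellissard--Guarneri--Schulz-Baldes \cite{BGSB} bounded phase-averaged transport from below by dimensions of $k$ for Harper-type operators, and Li--You \cite{LY} found the second moment exponent of the critical almost Mathieu operator for almost every frequency. The second bound in \eqref{eq:moments} proves, for $p<1$ and all ergodic operators of finite range, one half of Pi\'echon's prediction \cite{Pi} that the $p$th transport exponent is the generalized dimension of $k$ of order $1-p$.

\item Kotani theory \cite{Ko,Si83} describes $\ZL$ up to sets of Lebesgue measure zero, and so gives no information on the spectral type when $\Sigma$ itself is such a set, beyond singularity. Damanik \cite[Problem~1]{Da} asked whether ergodic operators can have eigenvalues in $\ZL$. Theorem~\ref{t:spectral} excludes them almost surely outside a fixed set of dimension zero.

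\item A condition on $L$ is needed in Corollary~\ref{c:exact}, as the Anderson model shows. When $d>0$, the time average cannot be dropped unless the Fourier transform of $k$ decays, since $\E|\langle\delta_0,e^{-itJ}\delta_0\rangle|^2\ge|\widehat k(t)|^2$. Our convergence is in mean over $\omega$; we do not claim it for every $\omega$. Nor do we claim a formula for moments, which can be dominated by a vanishing fraction of the packet.
\end{enumerate}
\end{remark}

\subsection{Quantum Spin Systems}

For a finite interval $\Lambda\subseteq\Z$, the isotropic XY chain with couplings $a_j$ and fields $b_j$ acts on $\bigotimes_{j\in\Lambda}\C^2$ by
\[
H_\Lambda=\frac12\sum_{j,j+1\in\Lambda}a_j\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y\big)+\frac12\sum_{j\in\Lambda}b_j\sigma_j^z,
\]
where $\sigma^x,\sigma^y,\sigma^z$ are the Pauli matrices. Put $\tau^\Lambda_t(A)=e^{itH_\Lambda}Ae^{-itH_\Lambda}$, and let
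\[
\Gamma_n(t)=\lim_{\Lambda\uparrow\Z}2^{-|\Lambda|}\tr\big(\tau_t^\Lambda(\sigma_0^z)\sigma_n^z\big)
\]
be the spin correlation at infinite temperature. In \cite{DLY,F17}, ballistic transport yields a lower bound on the Lieb--Robinson velocity. With singular spectrum, the relevant quantity is the exponent $\gamma\ge0$ in an anomalous bound of the type introduced in \cite{DLLY}:
\begin{equation}\label{eq:LR}
\norm{[\tau_t^\Lambda(A),B]}\le C\|A\|\|B\|e^{-c(|n|-v|t|^\gamma)}
\end{equation}
for all $\Lambda$, all $t$, and all observables $A$ at site $0$ and $B$ at site $n$.

\begin{theorem}\label{t:spin}
\begin{enumerate}
\item[(a)] Let $a_j,b_j$ be any bounded real sequences, not necessarily ergodic, and let $J$ be the corresponding operator. If $M=\sum_{j\in\Lambda'}\sigma^z_j$ for an interval $\Lambda'\subseteq\Lambda$, then
\[
\norm{\tau_t^\Lambda(M)-M}\le C\,\Nc_{\sigma(J)}(t),\qquad t>0,
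\]
with an absolute constant $C$.
\item[(b)] Under the hypotheses of Corollary~\ref{c:exact}, for every $\delta>0$,
\[
\lim_{T\to\infty}\E_T\sum_{T^{d-\delta}\le1+|n|\le T^{d+\delta}}\Gamma_n(t)=1=\sum_n\Gamma_n(t).
\]
If \eqref{eq:LR} holds with positive probability, with $C,c,v>0$ depending on $\omega$, then $\gamma\ge d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $J_\Lambda$ be the truncation of $J$ to $\Lambda$. The Jordan--Wigner transformation \cite{LSM} gives fermion operators $c_j$ such that $\sigma_j^z=2c_j^*c_j-1$ and $H_\Lambda=q(J_\Lambda)+\text{const}$, where $q(B)=\sum B_{ij}c_i^*c_j$. Moreover, $\tau_t^\Lambda(q(B))=q(e^{itJ_\Lambda}Be^{-itJ_\Lambda})$, and $\|q(B)\|$ is at most the trace norm $\|B\|_1$.

(a) Let $P$ project onto $\ell^2(\Lambda')$. Then $\rank[J_\Lambda,P]\le4$, so Lemma~\ref{l:rank} below gives
\[
\|\tau_t^\Lambda(M)-M\|\le2\|[e^{-itJ_\Lambda},P]\|_1\le C\Nc_{\sigma(J_\Lambda)}(t).
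\]
An interval $[x-r,x+r]$ disjoint from $\sigma(J)$ contains at most two eigenvalues of $J_\Lambda$. Otherwise, a nonzero combination $\xi$ of the eigenvectors would vanish at both ends of $\Lambda$ and satisfy $\|(J-x)\xi\|\le r\|\xi\|$. Hence $\Nc_{\sigma(J_\Lambda)}\le3\Nc_{\sigma(J)}+2$.

(b) Wick's rule gives $\Gamma_n(t)=|\langle\delta_n,e^{-itJ}\delta_0\rangle|^2$, so the first claim is Corollary~\ref{c:exact}. Since $2i\sigma_n^z=[\sigma_n^x,\sigma_n^y]$, cyclicity of the trace gives $\Gamma_n(t)\le\frac12\sup_\Lambda\|[\tau_t^\Lambda(\sigma_0^z),\sigma_n^x]\|$. If \eqref{eq:LR} held with $\gamma<d$, then with positive probability the sum of $\Gamma_n(t)$ over $|n|\ge T^{(\gamma+d)/2}$ would tend to zero uniformly in $0\le t\le T$. This contradicts the first claim.
\end{proof}

Section~\ref{sec:upper} proves the upper bounds on transport. The lower bound rests on two estimates. Section~\ref{sec:decay} shows that a spectral measure rarely resembles a point mass on a scale $\eps$ at which $L(E+i\eps)$ is decaying. Section~\ref{sec:count} shows that an interval of length $1/L(E+i\eps)$ holds only logarithmically many states within $\eps$ of a spectrally typical energy $E$. We combine them in Section~\ref{sec:proof}. Appendix~\ref{sec:escape} records a standard propagation estimate, and Appendix~\ref{sec:spectral} proves Theorem~\ref{t:spectral}. Unless stated otherwise, $C$ is an absolute constant that may change from line to line.

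\section{Upper Bounds on Transport}\label{sec:upper}

The idea is that, in time $T$, an energy window of width $1/T$ can carry only a bounded number of states across a given bond.

Fix a smooth $\phi\ge0$, supported in $[-1,1]$, with $\sum_{j\in\Z}\phi(x-j)=1$. Given $T>0$ and a bounded set $A\subseteq\R$, let $f_A(E)$ be the sum of $\phi(TE-j)$ over those $j$ for which $[\frac{j-1}T,\frac{j+1}T]$ meets $A$. There are at most $4\Nc_A(T)$ terms, $0\le f_A\le1$, and $f_A=1$ on $A$. The next lemma uses a device familiar from the theory of trace class Hankel operators \cite{Pe}: one writes a function as a superposition of simple fractions.

\begin{lemma}\label{l:rank}
Let $H$ be a bounded self-adjoint operator and $P$ an orthogonal projection with $\rank[H,P]\le r$. Then
\[
\norm{[e^{-itH}f_A(H),P]}_1\le Cr\,\Nc_A(T),\qquad|t|\le T.
\]
\end{lemma}

\begin{proof}
It suffices to bound the contribution of each $j$ by $Cr$. Up to a phase, $e^{-itH}\phi(TH-j)$ equals $g(H')$, where $H'=TH-j$ and $g(x)=e^{-ixt/T}\phi(x)$. For nonreal $z$, the operator
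\[
[(H'-z)^{-1},P]=-(H'-z)^{-1}[H',P](H'-z)^{-1}
\]
has rank at most $r$ and norm at most $2/|\Im z|$. Its trace norm is therefore at most $2r/|\Im z|$.

Let $\zeta$ be a fixed smooth cutoff that equals one near $0$, and put $\tilde g(x+iy)=(g(x)+iyg'(x))\zeta(y)$. Since $|t|\le T$, we have $|\bar\partial\tilde g|\le C|y|$, and $\tilde g$ is supported in a fixed rectangle. The Helffer--Sj\"ostrand formula \cite[Chapter~2]{Dav},
\[
g(H')=\frac1\pi\iint\bar\partial\tilde g(z)\,(H'-z)^{-1}\,\dd x\,\dd y,
\]
now gives $\|[g(H'),P]\|_1\le Cr$.
\end{proof}

In the rest of this section, $C$ may depend on $\nu$ and on the range of $H$, and $|n|$ is the maximum norm.

\begin{lemma}\label{l:first}
For $H$ as in Theorem~\ref{t:moments} and $|t|\le T$,
\[
\E\sum_n|n|\,|\langle\delta_n,e^{-itH}f_A(H)\delta_0\rangle|^2\le C\Nc_A(T).
\]
\end{lemma}

\begin{proof}
Put $B=e^{-itH}f_A(H)$, and let $P$ project onto a cube $Q$ with $m^\nu$ sites. Then $\rank[H,P]\le Cm^{\nu-1}$. At least $m^{\nu-1}\min\{m,|n|\}$ sites $y\in Q$ satisfy $y+n\notin Q$. By stationarity and Lemma~\ref{l:rank},
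\[
m^{\nu-1}\sum_n\min\{m,|n|\}\,\E|\langle\delta_n,B\delta_0\rangle|^2
\le\E\|[B,P]\|_{\mathrm{HS}}^2\le2\,\E\|[B,P]\|_1\le Cm^{\nu-1}\Nc_A(T).
\]
Divide by $m^{\nu-1}$ and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:moments}]
Take $T=t$. Almost surely $f_\Sigma(H)$ is the identity, so the bound on $M_1$ is Lemma~\ref{l:first} with $A=\Sigma$.

Next, write $I_j=[j/t,(j+1)/t)$. Given $\ell>0$, let $A$ be the union of the $I_j$ with $k(I_j)\ge1/\ell$. We split $\delta_0$ into $f_A(H)\delta_0$ and its complement, and apply Lemma~\ref{l:first} to the first part:
\[
\E\|(1-\Pi_\ell)e^{-itH}\delta_0\|^2\le\frac{C\Nc_A(t)}\ell+2k(\R\setminus A)\le C\sum_j\min\{k(I_j),1/\ell\}.
\]
The bound on $M_p$ follows, because $\int_0^\infty p\ell^{p-1}\min\{x,1/\ell\}\,\dd\ell=x^{1-p}/(1-p)$.

Finally, $M_p\le M_1^p$ for $p\le1$. The power series of $e^{-itH}$ shows that, for a large constant $v$ and $t\ge1$, the sites $|n|>vt$ contribute a bounded amount to $M_p(t)$. Thus $M_p(t)\le(vt)^{p-1}M_1(t)+O(1)$ for $p\ge1$.
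\end{proof}

We shall twice use the following reduction. If $B$ is a contraction and $\varphi$ is a state, then
\begin{equation}\label{eq:truncate}
\|B\varphi\|\le\sum_{|n|\le m}\|B\delta_n\|+\|(1-\Pi_m)\varphi\|,
\end{equation}
and the last term tends to zero in $L^2(\Omega)$ as $m\to\infty$. To prove $\E\|B\varphi\|^2\to0$ uniformly over a family of random contractions, it is therefore enough to treat each $\varphi=\delta_n$.

\begin{proof}[Proof of Theorem~\ref{t:two}(b)]
Let $A=\{E:\ell k_T(E)\ge T^\delta\}$. We may assume $A\ne\emptyset$, so that $\ell\ge T^\delta$. A subset of $A$ whose points are more than $2/T$ apart has at most $\ell T^{-\delta}$ elements. Hence $\Nc_A(T)\le4\ell T^{-\delta}$.

Put $B=(1-\Pi_\ell)e^{-itJ}f_A(J)$. If $T^\delta\ge2|n|$, then Lemma~\ref{l:first} and stationarity give $\E\|B\delta_n\|^2\le CT^{-\delta}$. By \eqref{eq:truncate}, $\E\|B\varphi\|\to0$ uniformly. It remains to observe that
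\begin{align*}
\|\Pi_\ell e^{-itJ}\varphi\|^2
&\ge2\Re\langle\Pi_\ell e^{-itJ}\varphi,e^{-itJ}f_A(J)\varphi\rangle-\|f_A(J)\varphi\|^2\\
&\ge\int(2f_A-f_A^2)\,\dd\mu_\varphi-2\|B\varphi\|
\ \ge\ \mu_\varphi(A)-2\|B\varphi\|.\qedhere
\end{align*}
\end{proof}

\section{Decay of Spectral Measures Across Scales}\label{sec:decay}

Let $K_\eps(x)=\eps^2/(\eps^2+x^2)$. For a finite interval $\Lambda\subseteq\Z$, put $\mu_\Lambda=\sum_{n\in\Lambda}\mu_n$ and
\[
\rho_\Lambda(E,\eps)=\int K_\eps(x-E)\,\dd\mu_\Lambda(x),\qquad
\kappa(E,\eps)=\int K_\eps(x-E)\,\dd k(x).
\]
We write $\rho_n$ when $\Lambda=\{n\}$. One may think of $\rho_\Lambda$ as the number of states in $\Lambda$ with energy within $\eps$ of $E$. Its rate of change is
\begin{equation}\label{eq:rhodot}
\dot\rho_\Lambda(E,\eps)=\eps\,\partial_\eps\rho_\Lambda(E,\eps)=\int\frac{2\eps^2(x-E)^2}{(\eps^2+(x-E)^2)^2}\,\dd\mu_\Lambda(x)\ge0.
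\end{equation}

Let $\mathcal I_\eps$ be the family of intervals $[j\eps,(j+1)\eps)$, $j\in\Z$. We have
\begin{equation}\label{eq:kernel}
K_\eps(x-E)\le3K_\eps(x-E')\ \text{ if }|E-E'|\le\eps,
\qquad
\sum_{I\in\mathcal I_\eps}\sup_{E\in I}\kappa(E,\eps)\le3\pi.
\end{equation}
The first inequality is elementary, and it implies the second because $\int\kappa\,\dd E=\pi\eps$. By \eqref{eq:thouless}, $L$ is positive and harmonic in the upper half-plane, and $\kappa=\eps\,\partial_\eps L(E+i\eps)$. Harnack's inequality, in the form $|\nabla L|\le L/\Im z$, gives
\begin{equation}\label{eq:harnack}
s(E,\eps):=\frac{\kappa(E,\eps)}{L(E+i\eps)}\le1,\qquad
L(E+i\eps)\le3L(E'+i\eps)\ \text{ if }|E-E'|\le\eps.
\end{equation}
Thus $s$ is the slope of $\log L(E+i\eps)$ against $\log\eps$.

We sample the energy from the spectral measure of the operator itself. That is, we use the probability measure on $\Omega\times\R$ given by
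\[
\M_\Lambda(\mathcal A)=\frac1{|\Lambda|}\,\E\,\mu_\Lambda\big(\{E:(\omega,E)\in\mathcal A\}\big).
\]
The result of this section says that $\rho_\Lambda$ usually decays on those scales on which $L$ does.

\begin{prop}\label{p:decay}
For all $\Lambda$, all $\eps>0$, and all $\delta,\eta\in(0,1)$,
\[
\M_\Lambda\set{s(E,\eps)\ge\delta\ \text{ and }\ \dot\rho_\Lambda(E,\eps)\le\eta\,\rho_\Lambda(E,\eps)}\le\frac{C}{\delta\log(1/\eta)}.
\]
\end{prop}

When $\dot\rho_n/\rho_n$ is small, the $n$th column of the resolvent is nearly a multiple of a real vector. We will see that each unit of spectral weight of this kind forces the Weyl solution to drop by a large factor. The Lyapunov exponent limits how often this can happen.

Fix $z=E+i\eps$ and put $G=(J-z)^{-1}$, so that $\rho_n=\rho_n(E,\eps)=\eps^2\|G\delta_n\|^2$. Let $u\ne0$ solve $Ju=zu$ and be square summable at $+\infty$; it is unique up to a scalar. Define
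\[
w_n=\sum_{m\ge n}|u_m|^2,\qquad\rho_n^+=\eps^2\sum_{m\ge n}|\langle\delta_m,G\delta_n\rangle|^2.
\]

\begin{lemma}\label{l:real}
Let $0<\sigma<1$ and let $x\le y$ be integers. If
\[
\sum_{m\ge x}|\Im u_m|^2\le\sigma^4w_x\qquad\text{and}\qquad w_y\ge\sigma w_x,
\]
then $\sum_{n=x}^y\rho_n^+\le9$.
\end{lemma}

\begin{proof}
Multiplying $u$ by a positive number, we may assume $w_x=1$. Let
\[
W_n(f,g)=a_{n-1}(f_ng_{n-1}-f_{n-1}g_n).
\]
If $Jf=\zeta f$ and $Jg=\zeta'g$, then $W_{n+1}(f,g)-W_n(f,g)=(\zeta-\zeta')f_ng_n$. Let $v$ be the solution of $Jv=zv$ that is square summable at $-\infty$ and has $W(u,v)=1$. Then $\langle\delta_m,G\delta_n\rangle=u_mv_n$ for $m\ge n$, so
\begin{equation}\label{eq:rhoplus}
\rho_n^+=\eps^2|v_n|^2w_n\le\eps^2|v_n|^2,\qquad n\ge x.
\end{equation}
Summing the increments of $W$ gives $W_n(u,\bar u)=-2i\eps w_n$ and $W_n(v,\bar v)=2i\eps\sum_{m<n}|v_m|^2$. The algebraic identity
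\[
|W_n(u,v)|^2-|W_n(\bar u,v)|^2=W_n(u,\bar u)\,W_n(v,\bar v)
\]
therefore shows that $|W_n(\bar u,v)|\le1$. Put
\[
c=\frac{W_x(\bar u,v)-1}{2i\eps},\qquad h=v-cu,\qquad e_n=W_n(\bar u,h)-1.
\]
Then $\eps|c|\le1$, $W(u,h)=1$, and $e_x=0$.

Any three sequences satisfy $h_nW_n(u,\bar u)+u_nW_n(\bar u,h)+\bar u_nW_n(h,u)=0$. In our case, this reads
\begin{equation}\label{eq:plucker}
2i\eps w_nh_n=u_ne_n+2i\Im u_n.
\end{equation}
Since $e_{n+1}-e_n=-2i\eps\bar u_nh_n$, we obtain
\[
e_{n+1}=\frac{w_{n+1}}{w_n}\,e_n-\frac{2i\,\bar u_n\Im u_n}{w_n}.
\]
For $x\le n\le y$ we have $w_n\ge\sigma$, so the Cauchy--Schwarz inequality gives
\[
|e_n|\le\frac2\sigma\sum_{m\ge x}|u_m||\Im u_m|\le2\sigma.
\]
By \eqref{eq:plucker}, $\eps|h_n|\le|u_n|+\sigma^{-1}|\Im u_n|$ on $[x,y]$. The norm of $\eps h$ in $\ell^2([x,y])$ is thus at most $2$, and that of $\eps v=\eps h+\eps cu$ is at most $3$. Now apply \eqref{eq:rhoplus}.
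\end{proof}

Call a site $n$ \emph{$\sigma$-real at $z$} if, for some $\theta\in\R$,
\[
\|\Im(e^{i\theta}G\delta_n)\|^2\le\tfrac12\sigma^4\|G\delta_n\|^2,
\]
where the imaginary part is taken entrywise.

\begin{lemma}\label{l:weight}
Let $\mathcal R$ be the set of sites that are $\sigma$-real at $z$. Then
\[
\E\big[\rho_0\,\chi_{\mathcal R}(0)\big]\le\frac{72\,L(z)}{\log(1/\sigma)}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal R^+=\{n\in\mathcal R:\rho_n^+\ge\rho_n/2\}$. If $x\in\mathcal R^+$, then $e^{i\theta}G\delta_x$ agrees on $[x,\infty)$ with a nonzero multiple of $u$ that satisfies the first hypothesis of Lemma~\ref{l:real}. Note that the ratios $w_n/w_x$ do not depend on the choice of multiple.

Let $x_1$ be the first point of $\mathcal R^+\cap[1,m]$. Given $x_i$, let $x_{i+1}$ be the first later point of this set with $w_{x_{i+1}}<\sigma w_{x_i}$. If the process yields $q$ points, then $(q-1)\log(1/\sigma)\le\log(w_1/w_m)$. Applying Lemma~\ref{l:real} at each $x_i$, we get
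\begin{equation}\label{eq:blocks}
\sum_{n\in\mathcal R^+\cap[1,m]}\rho_n\le18q\le18+\frac{18\log(w_1/w_m)}{\log(1/\sigma)}.
\end{equation}
Since $\|A_z(m)^{-1}\|=\|A_z(m)\|$, we also have
\[
2\eps w_1=|W_1(u,\bar u)|\le|u_1|^2+|a_0u_0|^2\le R^2\|A_z(m)\|^2w_m.
\]
Take expectations in \eqref{eq:blocks}, divide by $m$, and let $m\to\infty$. By stationarity,
\[
\E[\rho_0\chi_{\mathcal R^+}(0)]\le36L(z)/\log(1/\sigma).
\]
For $n\in\mathcal R\setminus\mathcal R^+$, at least half of $\|G\delta_n\|^2$ lies on $(-\infty,n]$. These sites obey the same bound, by the same argument for the reflected family, which has the same Lyapunov exponent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decay}]
Enlarging $C$, we may assume $\eta\le10^{-4}$. Put $\sigma=\eta^{1/8}$, so that $54\eta\le\sigma^4$. Only those $I\in\mathcal I_\eps$ that contain a point $E_I$ with $s(E_I,\eps)\ge\delta$ matter. Fix such an $I$, and let $z=E_I+i\eps$ and $G=(J-z)^{-1}$.

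Suppose that $E\in I$ and $\dot\rho_n(E,\eps)\le2\eta\rho_n(E,\eps)$. With $e^{i\theta}=(E-z)/|E-z|$, we have
\[
\Big|\Im\frac{e^{i\theta}}{x-z}\Big|=\frac{\eps|x-E|}{|E-z||x-z|^2}\le\frac{3|x-E|}{\eps^2+(x-E)^2},\qquad x\in\R.
\]
Because $J$ has real entries, $\Im(g(J)\delta_n)=(\Im g)(J)\delta_n$ for every bounded Borel function $g$. So \eqref{eq:rhodot} and \eqref{eq:kernel} give
\[
\|\Im(e^{i\theta}G\delta_n)\|^2\le\frac{9\dot\rho_n(E,\eps)}{2\eps^2}\le\frac{9\eta\rho_n(E,\eps)}{\eps^2}\le27\eta\|G\delta_n\|^2.
\]
Thus $n$ belongs to the set $\mathcal R$ of sites that are $\sigma$-real at $z$.

Now suppose that $\dot\rho_\Lambda(E,\eps)\le\eta\rho_\Lambda(E,\eps)$ for some $E\in I$. The sites with $\dot\rho_n\le2\eta\rho_n$ then account for at least half of $\rho_\Lambda(E,\eps)$. Therefore
\[
\mu_\Lambda(I)\le2\rho_\Lambda(E,\eps)\le4\sum_{n\in\Lambda\cap\mathcal R}\rho_n(E,\eps)\le12\sum_{n\in\Lambda\cap\mathcal R}\rho_n(E_I,\eps).
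\]
By Lemma~\ref{l:weight}, the part of our event with $E\in I$ has $\M_\Lambda$-measure at most
\[
\frac{CL(z)}{\log(1/\eta)}\le\frac{C\kappa(E_I,\eps)}{\delta\log(1/\eta)}.
\]
Sum over $I$ and use \eqref{eq:kernel}.
\end{proof}

\section{Counting States at a Typical Energy}\label{sec:count}

At a fixed energy, $\E\rho_\Lambda=|\Lambda|\kappa\le|\Lambda|L(E+i\eps)$. We need a similar bound when $E$ is drawn from $\mu_\Lambda$. This favors exactly the energies at which $\rho_\Lambda$ is large, so the bound at fixed energy does not apply.

\begin{prop}\label{p:count}
For all $\Lambda$, all $0<\eps\le1$, and all $K\ge2$,
\[
\M_\Lambda\set{\rho_\Lambda(E,\eps)\ge K\Big(|\Lambda|L(E+i\eps)+\log\frac{6R}\eps\Big)}\le\frac C{\log K}.
\]
\end{prop}

The tool is the following inequality. It can be viewed as the comparison principle of potential theory (compare \cite{BT}) for $U$ and the multiples $\lambda V$, integrated against $\dd\lambda/\lambda$. Its right-hand side is linear in $U$, which lets us average over a random $U$.

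\begin{lemma}\label{l:entropy}
Let $U$ and $V$ be positive and harmonic near the closed half-plane $\{E+iy:y\ge\eps\}$. Suppose that $U/V\to1$ at infinity, and that $U_y,V_y\ge0$ on the line $y=\eps$. Then, on that line,
\[
\int_\R\log_+\Big(\frac U{3V}\Big)U_y\,\dd E\le\int_\R\frac UV\,V_y\,\dd E.
\]
\end{lemma}

\begin{proof}
Choose a smooth $\Phi$ on $[0,\infty)$ that vanishes on $[0,2]$ and has $0\le\Phi''(r)\le1/r$, with equality for $r\ge3$. Then
\[
\Phi'(r)\ge\log_+(r/3),\qquad r\Phi'(r)-\Phi(r)=\int_0^rx\,\Phi''(x)\,\dd x\le r.
\]
Put $r=U/V$ and $F=V\Phi(r)$. The function $F$ vanishes near infinity, and $\Delta F=V\Phi''(r)|\nabla r|^2\ge0$. By the divergence theorem, $\int F_y\,\dd E\le0$ on the line $y=\eps$. Since
\[
F_y=\Phi'(r)U_y-\big(r\Phi'(r)-\Phi(r)\big)V_y,
\]
the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:count}]
We may take $\Lambda=[1,\ell]$. Write $D_{m,n}(z)=\det(z-J_{[m,n]})$, with the empty determinant equal to one, and define
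\[
U(z)=\log\frac{|D_{1,\ell}(z)|}{a_1\cdots a_\ell}+\log\frac{6R}\eps,\qquad
V(z)=\ell L(z)+\log\frac{6R}\eps.
\]
Both functions are harmonic in the upper half-plane and equal $\ell\log|z|+O(1)$ at infinity, and $V\ge1$. By Cramer's rule, the $(1,\ell)$ entry of $(J_\Lambda-z)^{-1}$ has modulus $a_1\cdots a_{\ell-1}/|D_{1,\ell}(z)|$. This is at most $1/\Im z$, so $U>0$ for $\Im z\ge\eps/2$.

Next we bound $\E U$ on the line $\Im z=\eps$. Cramer's rule for a diagonal entry gives
\[
|D_{1,m+n-1}|\ge\eps\,|D_{1,m-1}|\,|D_{m+1,m+n-1}|.
\]
Hence $g(m)=\E\log(\eps|D_{1,m-1}|)$ is superadditive. Since $g(m)/m$ tends to $\int\log|z-x|\,\dd k(x)$, we get $g(m)\le m(L(z)+\E\log a)$ for every $m$. Taking $m=\ell+1$,
\[
\E U(z)\le(\ell+1)L(z)+\log\frac R\eps+\log\frac{6R}\eps\le2V(z).
\]

On the same line, $\eps V_y=\ell\kappa$ and $\eps U_y=\tilde\rho$, where $\tilde\rho(E)=\tr K_\eps(J_\Lambda-E)$. As $V$ is not random, Lemma~\ref{l:entropy} yields
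\begin{equation}\label{eq:entropy}
\E\int\log_+\Big(\frac U{3V}\Big)\tilde\rho\,\frac{\dd E}\eps\le2\int V_y\,\dd E=2\pi\ell.
\end{equation}
Harnack's inequality in the half-plane $\Im z>\eps/2$ gives $\tilde\rho\le2U$. Decoupling $\Lambda$ from its complement changes the resolvent of $J$ by an operator of rank at most $4$ and norm at most $2/\eps$. Therefore $|\rho_\Lambda-\tilde\rho|\le8$.

Let $B_K=\{E:\rho_\Lambda(E,\eps)\ge KV(E+i\eps)\}$, and suppose $K\ge16$. On $B_K$ we have $\tilde\rho\ge\rho_\Lambda/2$, and hence $U/V\ge K/4$. So \eqref{eq:entropy} implies
\[
\E\int_{B_K}\rho_\Lambda(E,\eps)\frac{\dd E}\eps\le\frac{4\pi\ell}{\log(K/12)}.
\]
If $x\in B_{9K}$, then $[x-\eps,x+\eps]\subseteq B_K$ by \eqref{eq:kernel} and \eqref{eq:harnack}. Consequently,
\[
\int_{B_K}\rho_\Lambda(E,\eps)\frac{\dd E}\eps\ge\int_{B_{9K}}\int_{x-\eps}^{x+\eps}K_\eps(x-E)\frac{\dd E}\eps\,\dd\mu_\Lambda(x)=\frac\pi2\,\mu_\Lambda(B_{9K}).
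\]
Thus $\M_\Lambda(B_{9K})\le8/\log(K/12)$ for $K\ge16$, which proves the proposition.
\end{proof}

\section{Proof of the Spreading Law}\label{sec:proof}

We follow $\rho_\Lambda(E,\eps)$ as $\eps$ decreases to $1/T$. On the scale where $|\Lambda|L(E+i\eps)$ falls below one, Proposition~\ref{p:count} bounds it by a power of $\log T$. If $L$ then drops by a further power of $T$, Proposition~\ref{p:decay} makes $\rho_\Lambda$ small. At that point, $\Lambda$ has no room for the wave packet.

\begin{prop}\label{p:empty}
Let $0<\delta<1$. For $T\ge T_0(\delta,R)$ and every finite interval $\Lambda$,
\[
\M_\Lambda\set{|\Lambda|L(E+i/T)\le T^{-\delta}\ \text{ and }\ \rho_\Lambda(E,1/T)>\frac1{\log T}}\le\frac{C}{\delta^2\log\log T}.
\]
\end{prop}

\begin{proof}
Let $N=\log T$. We write $\eps=e^{-\tau}$ with $0\le\tau\le N$, and regard $L(E+i\eps)$, $s$, $\rho_\Lambda$ and $\dot\rho_\Lambda$ as functions of $\tau$. Put $q=\lceil2/\delta\rceil$ and $\tau_j=jN/q$ for $0\le j\le q$. We discard two events.
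\begin{enumerate}
\item[(i)] For some $j$, we have $\rho_\Lambda(\tau_j)\ge N\big(|\Lambda|L(\tau_j)+\tau_j+\log6R\big)$. By Proposition~\ref{p:count}, this has measure at most $C/(\delta\log N)$.
\item[(ii)] The set of $\tau\in[0,N]$ with $s\ge\delta/4$ and $\dot\rho_\Lambda\le N^{-1/2}\rho_\Lambda$ has length at least $\delta N/8$. By Proposition~\ref{p:decay}, Fubini's theorem and Markov's inequality, this has measure at most $C/(\delta^2\log N)$.
\end{enumerate}

Take $(\omega,E)$ outside both events, with $|E|\le R$ and $|\Lambda|L(E+i/T)\le T^{-\delta}$. The function $\lambda(\tau)=\log(|\Lambda|L(\tau))$ satisfies
\[
\lambda'=-s\in[-1,0],\qquad\lambda(N)\le-\delta N,\qquad\lambda(0)\ge\log\kappa(E,1)\ge-\log(1+4R^2).
\]
Let $j$ be the least index with $\lambda(\tau_j)\le0$. For large $N$, we have $\lambda(\tau_j)\ge-\delta N/2$, whether $j=0$ or $j>0$. Hence $\int_{\tau_j}^Ns\,\dd\tau\ge\delta N/2$. Since $s\le1$, it follows that $s\ge\delta/4$ on a subset of $[\tau_j,N]$ of length at least $\delta N/4$.

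As (ii) fails, $\dot\rho_\Lambda/\rho_\Lambda>N^{-1/2}$ on a subset of $[\tau_j,N]$ of length at least $\delta N/8$. As (i) fails, $\rho_\Lambda(\tau_j)\le2N^2$. Therefore
\[
\rho_\Lambda(N)=\rho_\Lambda(\tau_j)\exp\Big(-\int_{\tau_j}^N\frac{\dot\rho_\Lambda}{\rho_\Lambda}\,\dd\tau\Big)\le2N^2e^{-\delta\sqrt N/8}\le\frac1N
\]
for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}(a)]
We may assume $\delta<1$. Let $\Lambda_0=[-\ell,\ell]\cap\Z$, and define the random set
\[
\mathcal D=\set{E:\ell L(E+i/T)\le T^{-\delta},\ \rho_{\Lambda_0}(E,1/T)>1/\log T}.
\]
Lemma~\ref{l:escape} gives $\E_T\|\Pi_\ell e^{-itJ}\chi_{B\setminus\mathcal D}(J)\varphi\|^2\le C/\log T$. It remains to show that $\E\|\chi_{\mathcal D}(J)\varphi\|^2\to0$ uniformly in $\ell$. By \eqref{eq:truncate}, we may take $\varphi=\delta_n$.

Put $m=\lfloor\ell\rfloor+|n|$ and $\Lambda=[-2m,2m]\cap\Z$. For $T$ large in terms of $n$ and $\delta$, we have $|\Lambda|\le T^{\delta/2}\ell$. Let $\mathcal D'$ be the event of Proposition~\ref{p:empty} for this $\Lambda$, with $\delta/2$ in place of $\delta$. If $|j|\le m$, then $\Lambda_0+j-n\subseteq\Lambda$, so stationarity gives $\E\mu_n(\mathcal D)\le\E\mu_j(\mathcal D')$. Averaging over these $j$, we find $\E\mu_n(\mathcal D)\le2\,\M_\Lambda(\mathcal D')\to0$.
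\end{proof}

We now check that the two lengths in Theorem~\ref{t:two} agree on $\ZL_+$.

\begin{lemma}\label{l:compare}
For each $E\in\ZL_+$ there are $c_E,C_E>0$ such that $L(E+i\eps)\le C_E\eps^{c_E}$ for $\eps\le1$. Moreover, for every $\delta>0$,
\[
\lim_{T\to\infty}k\big(\{E\in\ZL_+:L(E+i/T)>T^\delta k_T(E)\}\big)=0.
\]
\end{lemma}

\begin{proof}
Let $E\in\ZL_+$ and $0<c<\min\{1,\underline d(E)\}$. Then $k([E-y,E+y])\le C_Ey^c$ for all $y>0$, and so $\kappa(E,y)\le C_Ey^c$. By \eqref{eq:thouless} and monotone convergence, $L(E+i\eps)\to L(E)=0$ as $\eps\downarrow0$. Hence
\[
L(E+i\eps)=\int_0^\eps\kappa(E,y)\frac{\dd y}y,
\]
which proves the first claim. Split this integral at $y=\eps^{2/c}$. The lower part is at most $C_E\eps^2$. Since $\kappa(E,\cdot)$ is increasing and $\kappa(E,\eps)\ge\eps^2\kappa(E,1)$, we obtain
\begin{equation}\label{eq:Lkappa}
L(E+i\eps)\le C_E\,\kappa(E,\eps)\log(1/\eps),\qquad\eps\le1/2.
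\end{equation}
If $E\in I\in\mathcal I_{1/T}$, then $k_T(E)\ge k(I)$. So \eqref{eq:kernel} gives
\[
\int\frac{\kappa(E,1/T)}{k_T(E)}\,\dd k(E)\le3\pi.
\]
The second claim follows from this, Markov's inequality and \eqref{eq:Lkappa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The measure $\bar\mu=\E\mu_\psi$ is carried by $\G$. It is absolutely continuous with respect to $k$, because $k(A)=0$ implies $\chi_A(J)=0$ almost surely. For $0<\alpha<1$, define the projections
\[
P_\alpha=e^{itJ}\Pi_{T^\alpha}e^{-itJ},\qquad F_\alpha=\chi_{\{d_T\le\alpha\}}(J).
\]
Then
\begin{equation}\label{eq:layer}
e^{itJ}Y_Te^{-itJ}-d_T(J)=\int_0^1(F_\alpha-P_\alpha)\,\dd\alpha,
\end{equation}
and
\begin{equation}\label{eq:proj}
\|(F_\alpha-P_\alpha)\psi\|^2=\|F_\alpha\psi\|^2-\|P_\alpha\psi\|^2+2\Re\langle\psi,P_\alpha(1-F_\alpha)\psi\rangle.
\end{equation}
Fix $\alpha$ and $\delta>0$, and put $m_T(\alpha)=\bar\mu(\{|d_T-\alpha|\le2\delta\})$. We apply Theorem~\ref{t:two} with $\ell=T^\alpha$.

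\medskip
\noindent\textbf{Slow energies.} Part (b) gives $\E_T\|P_\alpha\psi\|^2\ge\bar\mu(\{d_T\le\alpha-\delta\})-o(1)$. Thus
\[
\E_T\big(\|F_\alpha\psi\|^2-\|P_\alpha\psi\|^2\big)\le m_T(\alpha)+o(1).
\]

\noindent\textbf{Fast energies.} Split $\{d_T>\alpha+2\delta\}$ into the set $B$ on which $L(E+i/T)\le T^{-\alpha-\delta}$ and the remainder $B'$. On $B'$ we have $L(E+i/T)>T^\delta k_T(E)$, so $\bar\mu(B'\cap\ZL_+)\to0$ by Lemma~\ref{l:compare}. On the rest of $\G$ we have $d_T\to0$ pointwise. Hence $\bar\mu(B')\to0$. Applying part (a) to $B$, we get
\[
\E_T\|P_\alpha(1-F_\alpha)\psi\|\le m_T(\alpha)^{1/2}+o(1).
\]

\noindent\textbf{Conclusion.} By \eqref{eq:proj}, $\E_T\|(F_\alpha-P_\alpha)\psi\|^2\le3m_T(\alpha)^{1/2}+o(1)$ for each $\alpha$. Since $\int_0^1m_T(\alpha)\,\dd\alpha\le4\delta$, formula \eqref{eq:layer}, the Cauchy--Schwarz inequality and bounded convergence give
\[
\limsup_{T\to\infty}\E_T\norm{e^{itJ}Y_Te^{-itJ}\psi-d_T(J)\psi}^2\le6\sqrt\delta.
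\]
Let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exact}]
Here $k(\G)=1$ and $d\le1$, and $d_T\to d$ holds $k$-almost everywhere. By Theorem~\ref{t:main}, $\E_T\|(Y_T-d)e^{-itJ}\varphi\|^2\to0$. So the averaged mass on the sites with $1+|n|<T^{d-\delta}$ tends to zero. Theorem~\ref{t:two}(b), with $\ell=T^{d+\delta/2}$ and $\delta/4$ in place of $\delta$, gives the same for the sites with $1+|n|>T^{d+\delta}$.
\end{proof}

\appendix

\section{A General Escape Estimate}\label{sec:escape}

The following is a form of the argument of \cite{Gu,Co,Last}, stated for the spectral measure of an interval of sites. It holds for any Jacobi matrix.

\begin{lemma}\label{l:escape}
Let $\Pi$ project onto $\ell^2(\Lambda)$, and let $B$ be a Borel set on which $\rho_\Lambda(\cdot,1/T)\le\gamma$. Then, for every $\varphi\in\ell^2(\Z)$,
\[
\frac1T\int_0^T\|\Pi e^{-itJ}\chi_B(J)\varphi\|^2\,\dd t\le8e^2\gamma\|\varphi\|^2.
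\]
\end{lemma}

\begin{proof}
Let $\eps=1/T$, and assume $B\neq\emptyset$. Given $E\in\R$, let $E'$ be a nearest point of the closure of $B$. For $x\in B$ we have $|x-E'|\le2|x-E|$, so
\[
\|\Pi\chi_B(J)K_\eps(J-E)^{1/2}\|_{\mathrm{HS}}^2=\int_BK_\eps(x-E)\,\dd\mu_\Lambda(x)\le4\rho_\Lambda(E',\eps)\le4\gamma.
\]
By Plancherel's theorem,
\begin{align*}
\int_\R e^{-2\eps|t|}\|\Pi e^{-itJ}\chi_B(J)\varphi\|^2\,\dd t
&=\frac2{\pi\eps^2}\int\|\Pi\chi_B(J)K_\eps(J-E)\varphi\|^2\,\dd E\\
&\le\frac{8\gamma}{\pi\eps^2}\int\langle\varphi,K_\eps(J-E)\varphi\rangle\,\dd E=8\gamma T\|\varphi\|^2.\qedhere
\end{align*}
\end{proof}

\section{Continuity of Spectral Measures on $\ZL_+$}\label{sec:spectral}

We use two standard facts about a finite Borel measure on $\R$ \cite[Proposition~2.3]{Fa}. The set on which its lower local dimension vanishes has Hausdorff dimension zero. A Borel set of positive measure on which its upper local dimension is at least $c$ has packing dimension at least $c$.

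\begin{proof}[Proof of Theorem~\ref{t:spectral}]
For $0<\delta<1$, let $Z_\delta$ be the set of $E$ such that
\[
\liminf_{N\to\infty}\frac1N\,\big|\{\tau\in[0,N]:s(E,e^{-\tau})\ge\delta\}\big|\ge\delta.
\]
If $E\in\ZL_+$, then Lemma~\ref{l:compare} gives $\int_0^Ns(E,e^{-\tau})\,\dd\tau\ge c_EN-O(1)$. Since $s\le1$, it follows that $E\in Z_\delta$ for all small $\delta$.

Let $\mathcal A_\delta$ be the set of $(\omega,E)$ such that $E\in Z_\delta$ and $\mu_0$ has upper local dimension zero at $E$. On this set,
\[
\int_0^N\frac{\dot\rho_0}{\rho_0}(E,e^{-\tau})\,\dd\tau=\log\frac{\rho_0(E,1)}{\rho_0(E,e^{-N})}=o(N).
\]
Hence, for each $\eta\in(0,1)$, the set of $\tau$ at which both $s\ge\delta$ and $\dot\rho_0\le\eta\rho_0$ has lower density at least $\delta$. Fatou's lemma and Proposition~\ref{p:decay} give
\[
\delta\,\M_{\{0\}}(\mathcal A_\delta)\le\frac C{\delta\log(1/\eta)}.
\]
Letting $\eta\downarrow0$, we see that $\M_{\{0\}}(\mathcal A_\delta)=0$.

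By stationarity, for almost every $\omega$ and all $n$, the upper local dimension of $\mu_n$ is positive at $\mu_n$-almost every point of $\ZL_+$. By the second fact above, every $\mu_n$ vanishes on Borel subsets of $\ZL_+$ of packing dimension zero. The same is then true of every spectral measure.

Finally, $\underline d=0$ on $\ZL\setminus\ZL_+$. This set has Hausdorff dimension zero by the first fact, and H\"older continuity makes it empty.
\end{proof}

\end{document}
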